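\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\T}{\mathbb{T}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{\Large\textsc{Devil's staircases in quasiperiodically forced circle maps: arbitrary frequencies and rigidity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

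\begin{document}
\maketitle

\begin{abstract}
We study the fibred rotation number in twist families of quasiperiodically forced (qpf) circle diffeomorphisms of class $\mathcal C^2$. The frequency is an arbitrary irrational number and no perturbative assumption is made. We prove that a parameter interval without mode-locking can only occur in a rigid situation: all Lyapunov exponents vanish on it, almost all fibre maps are real-analytic, and they cannot all be entire unless they are rotations. In particular, every strange nonchaotic attractor is approximated by mode-locked parameters, and the rotation number of the qpf Arnold circle map is a devil's staircase for every irrational frequency, every non-zero subcritical nonlinearity and every $\mathcal C^2$ forcing function.

The proof combines a complex rotation number for forced maps with a multiscale analysis in which critical points are removed by resonances. The main difficulty is that several resonances may occur at once.
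\end{abstract}

\section{Introduction}

The rotation number of the Arnold circle map is a \emph{devil's staircase}: as a function of the twist parameter, it is locally constant on an open and dense set. The classical reason is short \cite{Ar,H79}. If a rational value were taken at a single parameter, then some iterate would be the identity, and this is impossible for an entire map other than a rotation. Under quasiperiodic forcing there are no periodic orbits, and strange nonchaotic attractors (SNA) may appear. Whether the staircase survives in the qpf Arnold circle map
\begin{equation}\label{e.arnold}
(\theta,x)\ \mapsto\ \Big(\theta+\omega,\ x+\tau+\frac a{2\pi}\sin(2\pi x)+g(\theta)\Big)
\end{equation}
has been discussed since the numerical work of Ding, Grebogi and Ott \cite{DGO}, who observed a staircase. Stark, Feudel, Glendinning and Pikovsky \cite{SFGP} later reported parameters for which the rotation number seems to increase strictly on a whole interval. J\"ager \cite{J13} singled out the question as a central open problem and conjectured that the SNA constructed in his paper are approximated by mode-locking plateaus.

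Wang and J\"ager \cite{WJ} proved such an approximation for Diophantine frequencies and strongly hyperbolic families with a particular geometry. Density of mode-locking is known when continuous perturbations in $\theta$ are allowed \cite{WZJ,Z,WZ}, and for certain flows close to rotations \cite{KWYZ}. These results do not give a staircase for a prescribed forcing function such as $b\sin(2\pi\theta)$. Much more is known for projective actions of $\mathrm{SL}(2,\R)$-cocycles, where the question is that of Cantor spectrum. It was answered for the almost Mathieu operator in \cite{AJ}. In the regime of positive Lyapunov exponents it was answered by Goldstein and Schlag \cite{GS} for typical frequencies, and very recently for all frequencies by Ge, Jitomirskaya and You \cite{GJY} and by Wang and Xu \cite{WX}. All these proofs use the linear structure.

Our aim is to treat the nonlinear problem for all frequencies, including the golden mean and Liouville numbers. Let $\cF$ be the set of $\mathcal C^2$ functions $F:\T\times\R\to\R$, $(\theta,x)\mapsto F_\theta(x)$, with $F_\theta(x+1)=F_\theta(x)+1$ and $\partial_xF>0$. Given an irrational $\omega$, we consider the twist family
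\[
f_\tau:\T^2\to\T^2,\qquad (\theta,x)\mapsto(\theta+\omega,F_\theta(x)+\tau),
\]
and its fibred rotation number $\rho(\tau)\in\R$ \cite{H83}. A \emph{plateau} is an open interval on which $\rho$ is constant. The \emph{exponent} of an ergodic measure $\mu$ is $\int\log\partial_xF\,d\mu$.

\begin{thm}\label{t.main}
Let $\omega$ be irrational and $F\in\cF$.
\begin{itemize}
\item[(a)] If $f_\tau$ has an ergodic measure with non-zero exponent, for instance if it has an SNA, then $\tau$ lies in the closure of the union of the plateaus.
\item[(b)] If all $F_\theta$ are entire and not all of them are translations, then $\rho$ is a devil's staircase.
\item[(c)] If $F_\theta$ fails to be real-analytic for a set of $\theta$ of positive measure, then $\rho$ is a devil's staircase.
\end{itemize}
\end{thm}

\begin{cor}\label{c.arnold}
For every irrational $\omega$, every $0<|a|<1$ and every $g\in\mathcal C^2(\T,\R)$, the rotation number of \eqref{e.arnold} is a devil's staircase.
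\end{cor}

Thus the intervals of strict monotonicity suggested in \cite{SFGP} do not exist in this range, and part (a) contains Conjecture~1.6 of \cite{J13}.

\begin{cor}\label{c.dense}
For every irrational $\omega$, mode-locking is open and dense among real-analytic qpf circle diffeomorphisms homotopic to the identity, in the uniform norm on a closed complex strip. The same holds in every $\mathcal C^r$-topology, $1\le r\le\infty$.
\end{cor}

Some hypothesis is needed in (b) and (c). If $F_\theta$ is the lift of a fixed M\"obius map, then $\rho$ is strictly increasing between its integer plateaus. We do not know whether all exceptions are projective up to a finite cover. The critical case $|a|=1$ is not treated.

The proof has two independent parts. The first one concerns zero exponents. We adapt Arnold's complex rotation number \cite{Ar2,Ri,BG} to forced maps and use it as the Lyapunov exponent is used in Kotani theory \cite{K,AK}. This gives linearising coordinates which depend holomorphically on $\tau$, and an argument of Hartogs type then shows that their inverses would be entire.

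The second part is a multiscale analysis in the tradition of \cite{Y,B,J09,J13}. Its outline is the same as in the linear theory \cite{GS,WX}. Monotonicity in the parameter gives finitely many critical points, half of which move in each direction, and a resonance is used to reduce their number. In \cite{WX} the reduction comes from the fact that the crossings are roots of a polynomial. For nonlinear maps nothing bounds their number, and a resonance may create new critical points. We overcome this in two steps. A Baire argument shows that, for suitable velocities of the critical points, the strongest resonances occur in pairs of opposite sign. An integral identity then shows that such pairs lower the number of crossings on average.

\section{Notation and Preliminaries}

\subsection{Notation.}
We write $\|y\|$ for the distance from $y$ to $\Z$. The letters $q<Q$ denote consecutive denominators of $\omega$, so that $1/(2Q)\le\|q\omega\|<1/Q$ and $\|n\omega\|\ge\|q\omega\|$ for $0<|n|<Q$.

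Let $z=(\theta,\tau)$. A \emph{$z$-orbit} is a real sequence with $x_{n+1}=F_{\theta+n\omega}(x_n)+\tau$, and $F_z^{[m,n]}$ is the map $x_m\mapsto x_n$. The \emph{profile} of the orbit is $\Phi(n)=\log\partial_xF_z^{[0,n]}(x_0)$, and its \emph{weights} are $p_n=e^{-\Phi(n)}$. For orbits depending on $z$, the chain rule gives
\begin{equation}\label{e.var}
p_n\,dx_n-p_m\,dx_m=\sum_{m<j\le n}p_j\,(d\tau-w_j\,d\theta),\qquad w_j=-\partial_\theta F_{\theta+(j-1)\omega}(x_{j-1}).
\end{equation}
We call $\sum p_jw_j/\sum p_j$ the \emph{slope} of the orbit segment. Fix $S>\sup|\partial_\theta F|$ and write $z\preceq z'$ if $\tau'-\tau\ge S|\theta'-\theta|$. The maps $F^{[m,n]}_z$, $m<n$, increase for this order. By sub- and superadditivity, $\int F_z^{[0,N]}(0)\,d\theta=N\rho(\tau)+O(1)$.

\subsection{Hyperbolic parameters.}
We call $\tau$ \emph{hyperbolic} if no ergodic measure of $f_\tau$ has exponent zero. This does not mean uniform hyperbolicity.

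\begin{lem}\label{l.MS}
If $\tau$ is hyperbolic, there is an integer $k$, the \emph{rank}, such that for almost every $\theta$ there are orbits $A^m<R^m<A^{m+1}$ $(m\in\Z)$ with $A^{m+k}=A^m+1$ and $R^{m+k}=R^m+1$ and the following properties. The profiles of the $A^m$ have negative asymptotic slopes and those of the $R^m$ positive ones. Any other orbit converges forwards to the adjacent $A^m$ and backwards to the adjacent $R^m$. The cyclic sequence of exponents does not depend on $\theta$.
\end{lem}
\begin{proof}
Reversing time if necessary, take an ergodic $\mu$ with negative exponent. By Pesin's stable manifold theorem, $\mu$-almost every point $x$ attracts an interval in its fibre, and the fibre measures of $\mu$ have finite support \cite{RW}. Over the ergodic base $(f_\tau,\mu)$, the upper endpoint of the basin of $x$ is an invariant graph. Its exponent cannot be negative, so it is positive. Take the upper endpoint of its backward basin, and so on. By recurrence, the interior of a basin contains no second invariant graph. The process must reach $x+1$, since otherwise the graphs, whose exponents alternate in sign, would converge to a graph with exponent zero. The $A^m$ are exactly the orbits that expand exponentially in backward time, and similarly for the $R^m$. Hence these sets depend measurably on $z$ alone. The last claim follows by ergodicity.
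\end{proof}

\subsection{Valleys.}
For a real sequence $\Psi$, the \emph{depth of the valley} at $t\in[m,n]$ is $\min\{\max_{[m,t]}\Psi,\max_{[t,n]}\Psi\}-\Psi(t)$. With $V[m,n]=2\max_{[m,n]}\Psi-\Psi(m)-\Psi(n)$ we have
\begin{equation}\label{e.V}
V[m,n]=V[m,t]+V[t,n]-2\cdot(\text{depth at }t).
\end{equation}
Let $\dd_N(z)$ be the supremum of the depths at $0\in[-N,N]$ of the sequences $\log(x'_n-x_n)$, where $x<x'\le x+1$ are $z$-orbits. It also bounds the depths of all profiles. Given $D\ge\log N$, we call $\tau$ \emph{$(N,D)$-tame} if
\[
\sum_{j\ge0}\int\big(\dd_{2^jN}(\theta,\tau)-D-6\log(2^jN)\big)^+d\theta\le e^{-D/2}.
\]
Part (a) below is an analogue of Wegner's estimate \cite{W}.

\begin{lem}\label{l.wegner}
(a) In any unit interval, the parameters that are not $(N,D)$-tame have measure at most $Ce^{-D/2}$.

(b) Let $\tau$ be $(N,D)$-tame. Let $\Psi$ be a random sequence over the rotation, with bounded stationary increments and $\Psi(n)/n\to\lambda_0$. Suppose that for all $N'$ its depth at $0\in[-N',N']$ is at most $\dd_{N'}$ and vanishes outside a fixed event of probability $\pi_0$. Then
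\[
\EE\,V[0,N]\le N|\lambda_0|+C\pi_0D+e^{-D/2}.
\]
\end{lem}
\begin{proof}
(a) Fix $\theta$ and suppose that $x<x'$ give a depth greater than $s$. Then $x_0'-x_0\le e^{-s}$. Put $I=[x_0,x_0+\eta]$ with $\eta=Ce^{-s}$, and assume $\eta<1/N$. The distortion is bounded as long as the iterates of $I$ are shorter than $1/N$. Hence they reach this length at some times $-N\le m<0<n\le N$. Raising $\tau$ by $\eta$ sends the iterate at time $m$ above the one at time $n$, and lowering $\tau$ by $\eta$ sends it below. So the increasing function $\tau\mapsto\int_0^1F_z^{[m,n]}(x)\,dx$, which gains $n-m$ on a unit interval, gains at least $N^{-2}$ on $[\tau-\eta,\tau+\eta]$. Summing over $m$ and $n$, we see that $\{\tau:\dd_N>s\}$ has measure at most $CN^5e^{-s}$. This bound is trivial if $\eta\ge1/N$. Now integrate in $s$ and $\theta$ and use Markov's inequality.

(b) We have $V[0,N']/N'\to|\lambda_0|$. By \eqref{e.V} and stationarity, $\EE V[0,N]-N|\lambda_0|$ is the sum over $j\ge0$ of $2^{-j}$ times the expected depth at $0\in[-2^jN,2^jN]$.
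\end{proof}

\section{Statement of the main results}

Let $\omega$ be irrational, $F\in\cF$, and let $J_0$ be an open interval.

\begin{thm}\label{t.zero}
Suppose almost no $\tau\in J_0$ is hyperbolic. Then all ergodic measures of all $f_\tau$, $\tau\in J_0$, have exponent zero, and $F_\theta$ is real-analytic for almost every $\theta$. If all $F_\theta$ are entire, then they are translations.
\end{thm}

\begin{thm}\label{t.hyp}
If the hyperbolic parameters in $J_0$ have positive measure, then $J_0$ contains a plateau.
\end{thm}

The proofs are given in Section~\ref{s.zero} and in Sections~\ref{s.msa}--\ref{s.res}, respectively. Together, the two statements show that the conclusions of Theorem~\ref{t.zero} hold on any interval without plateaus. This proves Theorem~\ref{t.main} and Corollary~\ref{c.arnold}. For Corollary~\ref{c.dense}, approximate $F_\theta(x)-x$ by a trigonometric polynomial that depends on $x$, and add a small constant. Openness follows from the monotonicity of $\rho$.

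\section{Intervals without hyperbolic parameters}\label{s.zero}

\subsection{The complex rotation number.}
Let $\eps=\im\tau>0$ and fix $\theta$. Take copies $\A_n$, $n\in\Z$, of $\A=\{0\le\im\zeta\le\eps\}/\Z$. Glue the point $x$ on the lower boundary of $\A_n$ to the point $F_{\theta+n\omega}(x)+\tau$ on the upper boundary of $\A_{n+1}$. The maps
\[
(x,y)\mapsto(1-y)x+y\big(F_{\theta+(n-1)\omega}(x)+\tau\big),\qquad 0\le y\le1,
\]
parametrise the $\A_n$ and fit together to a quasiconformal parametrisation of the glued surface by a standard cylinder. Its Beltrami coefficient is holomorphic in $\tau$ and continuous in $\theta$. By the Ahlfors--Bers theorem \cite{AB}, there is a conformal map $\Xi$ of the surface onto $\C/\Z$ with the same dependence.

Let $H_\theta(\tau,\cdot)$ be the lift of $\Xi|_{\A_0}$, normalised so that $H_\theta(\tau,\zeta)-\zeta$ has mean zero on horizontal circles, and let $u_\theta=\partial_\zeta H_\theta$. Then $H_\theta$ is holomorphic in $(\tau,\zeta)$. It is $\mathcal C^1$ up to the boundary, because the gluing maps have $\mathcal C^2$ extensions with Lipschitz Beltrami coefficients vanishing on the circle \cite[Chapter 15]{AIM}. By the uniqueness of $\Xi$ up to translations,
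\begin{equation}\label{e.conj}
H_{\theta+\omega}(\tau,F_\theta(x)+\tau)=H_\theta(\tau,x)+\phi_\theta(\tau)\qquad(x\in\R).
\end{equation}
Put $\varrho(\tau)=\int\phi_\theta(\tau)\,d\theta$. We claim that
\begin{equation}\label{e.kotani}
\im\varrho=\int\!\!\int_{\A}|u_\theta|^2\,d\mathrm{Area}\,d\theta,\qquad
\varrho'=\int\!\!\int_0^1u_\theta(\tau,x+iy)^2\,dx\,d\theta\quad(0\le y\le\eps).
\end{equation}
The first identity holds since $\Xi(\A_1\cup\dots\cup\A_N)$ has area $N\im\varrho+o(N)$. For the second, differentiate \eqref{e.conj} in $\tau$, multiply by $u_\theta\,dx=u_{\theta+\omega}(F_\theta+\tau)\,dF_\theta$ and integrate in $x$ and $\theta$. The terms containing $\partial_\tau H$ cancel by Cauchy's theorem.

\begin{lem}\label{l.koebe}
The function $\im\varrho$ is bounded for small $\eps$. If $s\in\R$ is not hyperbolic, then $\im\varrho(s+i\eps)\to0$ as $\eps\to0$.
\end{lem}
\begin{proof}
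Let $(x_n)$ be a $(\theta,s)$-orbit and fix $T\ge2$. On $\A_1\cup\dots\cup\A_T$ use the chart
\[
\A_n\ni x+iy\ \mapsto\ F^{[n,0]}_{(\theta,s)}(x)-x_0+i\big(p_ny-\eps(p_1+\dots+p_n)\big).
\]
For $\eps\le\eps(T)$, it is $2$-quasiconformal on a rectangle around the imaginary axis of height $\eps\sum_{n\le T}p_n$ and twice that width. A $2$-quasiconformal embedding of a disc into $\C/\Z$ has bounded oscillation on the concentric disc of half the radius. Indeed, by quasisymmetry its image contains a round disc whose radius is comparable to this oscillation, and that radius is at most $1/2$.

Join the points $x_1+i\eps/2\in\A_1$ and $x_T+i\eps/2\in\A_T$ by a chain of such discs. Then $\im\Xi$ differs at these points by at most $C(\log T+\mathrm{osc}_{[1,T]}\Phi)$. Integration against an invariant measure $\mu$ of $f_s$ gives
\[
(T-1)\im\varrho(s+i\eps)\le C\Big(\log T+\int\mathrm{osc}_{[1,T]}\Phi\,d\mu\Big).
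\]
Take $T=2$ for the first claim. For the second, take $\mu$ ergodic with exponent zero and let $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t.zero}.}
By Lemma~\ref{l.koebe}, the bounded harmonic function $\im\varrho$ has zero boundary values almost everywhere on $J_0$. So $\varrho$ extends holomorphically across $J_0$ and is real there. By \eqref{e.kotani}, the mean of $|u|^2$ over $\T\times\A$ equals $\im\varrho/\eps$, which is locally bounded. The mean of $2(\im u)^2$ equals $\im\varrho/\eps-\re\varrho'$, which tends to zero locally uniformly as $\eps\to0$. The means over horizontal circles are convex in the height, so the same bounds hold on the middle circle.

Hence $\tau\mapsto u_\theta(\tau,x+\tau/2)$, as a function with values in $L^2(\T^2)$, extends by reflection to a disc around any given $\tau_0\in J_0$. Expanding in a power series, we find a smaller disc on which, for almost every $\theta$, it is a bounded holomorphic function with values in $L^2(\T)$, real on the diameter.

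We use the two-constants theorem in the following form. If a holomorphic function is bounded by $M$ on a disc and by $m\le M$ on a fixed subdisc, then it is bounded by $m^\alpha M^{1-\alpha}$ on a given compact subset, with $\alpha>0$ depending only on the sets. The Fourier coefficients of $u_\theta(\tau,\cdot+\tau/2)$ are bounded on the disc and decay exponentially on a subdisc in the upper half-plane. So they decay exponentially near $\tau_0$. Thus $H_\theta(\tau,\zeta)$ is holomorphic for $\tau$ in a disc $\mathbb D$ around $\tau_0$ and $\zeta$ in a strip around $\R$, both independent of $\theta$, and it is real for real arguments. Equation \eqref{e.conj} persists on $\mathbb D$, with $\phi_\theta$ holomorphic and real on the diameter.

At $\tau=\tau_0$, the measures $|u_\theta|\,dx$ are therefore invariant and have full support, and $\|u_\theta\|_{L^2}$ is finite. By recurrence, no interval can shrink to a point in forward or backward time. So all exponents vanish. Further, each of the non-constant analytic functions in \eqref{e.conj} is locally a constant plus or minus a power of an analytic coordinate. Since $F_\theta$ is a diffeomorphism, the powers agree, and so $F_\theta$ is analytic.

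Now let all $F_\theta$ be entire. For $\im\tau>0$, the inverse $\Theta_\theta$ of $H_\theta$ extends holomorphically to the whole part of the cylinder above $\Xi(\A_0)$: on $\Xi(\A_{-n})$ we define it as $F_z^{[-n,0]}\circ\Xi^{-1}$. Consider
\[
b_j(\tau)=\int_0^1e^{-2\pi ijH_\theta(\tau,x)}dx=\int_{H_\theta(\tau,[0,1])}e^{-2\pi ij\zeta}\,\Theta_\theta'(\zeta)\,d\zeta .
\]
Moving the contour upwards shows that $b_j(\tau)$ decays faster than any exponential as $j\to-\infty$, locally uniformly for $\im\tau>0$. The first integral is holomorphic on $\mathbb D$, is bounded by $e^{C|j|}$, and satisfies $b_{-j}(\tau)=\overline{b_j(\bar\tau)}$. By the two-constants theorem, the decay is superexponential in both directions, locally uniformly on $\mathbb D$. Hence
\[
\Theta_\theta(\tau,\zeta)=\zeta+\sum_{j\ne0}\frac{b_j(\tau)}{2\pi ij}\,e^{2\pi ij\zeta}
\]
is holomorphic on $\mathbb D\times\C$. (The constant term vanishes by our normalisation.) By analytic continuation,
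\[
\Theta_{\theta+\omega}(\tau_0,\zeta+\phi_\theta)=F_\theta(\Theta_\theta(\tau_0,\zeta))+\tau_0\qquad(\zeta\in\C),
\]
with $\phi_\theta$ real. Since $\Theta_\theta(\zeta+1)=\Theta_\theta(\zeta)+1$, Picard's theorem shows that $\Theta_\theta$ is onto.

Apply Poincar\'e recurrence to $(\theta,\zeta)\mapsto(\theta+\omega,\zeta+\phi_\theta)$ on $\T^2$. For almost every $\theta$ there are $n_j\to\infty$ such that $\Theta_{\theta+n_j\omega}\to\Theta_\theta$ locally uniformly and the Birkhoff sums of $\phi$ tend to $0$ modulo $1$. Then $F_z^{[0,n_j]}$, minus suitable integers, converges pointwise to the identity on $\C$. So $F_\theta$ is injective on $\C$, and hence a translation. By continuity this holds for all $\theta$.\qed

\section{The multiscale analysis}\label{s.msa}

We now assume that $J_0$ contains no plateau and that its hyperbolic parameters have positive measure. \emph{Let $k$ be the least rank that occurs on a subset of $J_0$ of positive measure.}

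Below, $\lambda>0$ is a rate of contraction and $B$ is a large bound for the number and the velocities of the critical points. The constants $C,c>0$ depend only on $F$, $k$, $B$ and a lower bound for $\lambda$. We write $X\ll Y$ if $Y/X$ exceeds a sufficiently large constant of this kind.

\subsection{Free intervals.}
A time interval $W$ is \emph{$(\lambda,D)$-free} for $z$ if there are $z$-orbits $a^m<r^m<a^{m+1}$, called \emph{branches}, with $a^{m+k}=a^m+1$ and $r^{m+k}=r^m+1$, such that the following holds on $W$.
\begin{itemize}
\item[(F1)] For $s\le t$, we have $\Phi(t)-\Phi(s)\le-\lambda(t-s)+D$ along $a^m$, and $\Phi(t)-\Phi(s)\ge\lambda(t-s)-D$ along $r^m$.
\item[(F2)] Each orbit $x$ between adjacent branches $r$ and $a$ has a \emph{turning time} $t\in W$ with $\sum_{n<t}|x_n-r_n|+\sum_{n>t}|x_n-a_n|\le D$.
\end{itemize}

\begin{lem}\label{l.free}
Let $W$ be $(\lambda,D)$-free with $1\le D\ll|W|$.

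(a) Adjacent branches are at least $e^{-CD}$ apart. In (F2), the profile of $x$ has the increments of that of $r$ before $t$ and of that of $a$ after $t$, up to $CD$. For $n\le t$ we have $\log|x_n-r_n|\le\Phi(n)-\Phi(t)+CD$, with equality up to $CD$ unless $t$ is within $CD$ of the right end of $W$. The symmetric statement holds for $|x_n-a_n|$ and $n\ge t$.

(b) If $W$ is free for all $z$ in a rectangle, then the branches can be labelled and chosen with $\mathcal C^2$-norm at most $e^{CD}$ in $z$, with $a^m$ increasing and $r^m$ decreasing for $\preceq$. Here the first $CD$ times are excepted for $a^m$, and the last $CD$ times for $r^m$.
\end{lem}
\begin{proof}
(a) By (F1), the sum of $|r_n-a_n|$ over $T$ consecutive times is at least $cT-CD$. So $|r_n-a_n|\ge c$ somewhere in each interval of length $CD$, which gives the first claim. By (F2), it also shows that $x$ cannot stay close to $r$ for $CD$ steps after $t$, so that $|x_t-r_t|\ge e^{-CD}$. The rest is the distortion estimate provided by (F2).

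(b) An orbit that descends as in (F1) turns within $CD$ of the left end. So $a^m_n$ is determined up to $e^{CD-\lambda(n-\min W)}$. If $|z-z'|\le e^{-CD}$, then by \eqref{e.var} the $z'$-orbit with the initial value of $a^m$ stays $e^{CD}|z-z'|$-close to it and descends as well. Hence at time $\min W+CD$ the branches move in a Lipschitz way, up to errors much smaller than their distances. Label them continuously, smooth them with a partition of unity, and iterate. The bounds and the monotonicity follow from \eqref{e.var} and (F1). The $r^m$ are treated in backward time.
\end{proof}

Thus every profile on a free interval is a \emph{tent}: up to an error $CD$, it first rises and then falls, with rate at least $\lambda$.

\subsection{Frames.}
\begin{definition}
Let $1\ll\ell\ll L$ and $h\ge e^{-\ell}$. An interval $J\subset J_0$ of length $2h$ is a \emph{frame} with parameters $(\ell,L,\lambda)$ if for each $\theta$ the time axis can be divided alternately into \emph{gates} of length at most $\ell$ and \emph{corridors} of length between $L$ and $3L$, such that each corridor is $(\lambda,\ell)$-free for all $z$ in the \emph{box} $[\theta-Bh,\theta+Bh]\times J$.
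\end{definition}
Gates of length zero are allowed, so longer corridors can be cut. We may shrink $J$ and increase $\ell$, and we do so by bounded factors without mention in order to stay away from the boundaries of boxes.

For a gate $[n_1,n_2]$, take $a^m$ from the preceding corridor and $r^{m'}$ from the following one, and consider
\[
\Delta^{m,m'}(z)=F_z^{[n_1,n_2]}(a^m_{n_1})-r^{m'}_{n_2}.
\]
It has $\mathcal C^2$-norm at most $e^{C\ell}$, and $\partial_\tau\Delta^{m,m'}\ge c$. Its zero set is a \emph{crossing curve} $\tau=E(\theta)$ with $|E'|\le S$ and $|E''|\le e^{C\ell}$. The curves with the same $m$ are $e^{-C\ell}$-separated. Each point of such a curve carries a \emph{crossing orbit}, which descends before the gate and ascends after it. By \eqref{e.var}, $E'$ equals the slope of this orbit up to $e^{-cL}$.

The \emph{index map} $\iota_z$ of the gate is defined by $\Delta^{m,\iota_z(m)}\le0<\Delta^{m,\iota_z(m)-1}$. It is non-decreasing in $m$ and $z$, and $\iota_z(m+k)=\iota_z(m)+k$. So it is injective if and only if it is a shift. The gate is \emph{$D$-critical} for $z$ if $z$ is within $e^{-D}$ of a crossing curve.

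\begin{lem}\label{l.gate}
Let $\ell\ll D\ll L$.

(a) Suppose an orbit segment descends to a gate by at least $D$ and then ascends by at least $D$, within the adjacent corridors. Then $z$ is within $e^{-D+C\ell}$ of a crossing curve, and the slope of the segment is within $e^{-cD}$ of the slope of that curve.

(b) If a gate is not $D$-critical for $z$, then $\iota_z$ is a shift. Consequently, the crossing curves of the different branches agree up to $e^{-cL}$, together with their first derivatives.

(c) A time interval that meets no $D$-critical gate is $(\lambda-CD/L,\,CD)$-free.
\end{lem}
\begin{proof}
(a) By Lemma~\ref{l.free}(a), the orbit enters the gate within $e^{-D+C\ell}$ of some $a^m$ and leaves it equally close to some $r^{m'}$. This gives the first claim. Up to $e^{-cD}$, both slopes are determined by the times within $c'D$ of the gate, and there the orbit is $e^{-D/2}$-close to the crossing orbit.

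(b) Suppose $\iota_z$ is not injective. Then the same holds on a rectangle of size $\beta=e^{-CD}$, on which the gate stays non-critical. Choose $D\ll D_1\ll D_2\ll N\ll L$ with bounded ratios. By Lemma~\ref{l.wegner}(a), most $\tau$ in the rectangle are $(N,D_1)$-tame. Fix such a $\tau$. Outside a set of phases of measure $p=CNe^{-D_1/2}$, no valley in $[-N,N]$ is deeper than $2D_1$. As this interval meets at most one gate, all profiles on it are then tents with error $CD_1$, so that $V[0,N]\ge\lambda N/2$. By Lemma~\ref{l.wegner}(b), $\tau$ is hyperbolic. We show that its rank $k'$ is less than $k$, which contradicts the choice of $k$.

Choose $\theta$ at random, choose $x$ uniformly among the $2k'$ orbits $A^m,R^m$ modulo $1$, and let $x'$ be the next of these orbits. The sequence $\Psi(n)=\min\{\log(x'_n-x_n),-D_2\}$ is stationary. Let $\pi_0$ be the probability that $\Psi(0)<-D_2$. If this happens and the profile of $x$ is a tent, then $[x_0,x'_0]$ shrinks by a factor $e^{-\lambda N/2}$ by time $N$ or by time $-N$. Lemma~\ref{l.wegner}(b) gives
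\[
\tfrac14\lambda N(\pi_0-p)\le C\pi_0D_1+e^{-D_1/2},\qquad\text{so that}\quad\pi_0\le Cp.
\]
Now let $z$ lie in the rectangle, and place the gate at time $0$. Let $k''<k$ be the number of values of $\iota_z$ modulo $k$. Every orbit is either $e^{-cN}$-close at time $-N$ to one of the $k''$ branches $r^m$ with $\iota_z(m)\ne\iota_z(m+1)$, or $e^{-cN}$-close at time $N$ to one of $k''$ branches $a^m$. If $k'\ge k$, then at least $2k'-2k''$ adjacent pairs $x,x'$ are $e^{-D_2}$-close at one of these two times. Hence $2\pi_0\ge\beta/k$, which is impossible since $D_1\gg D$.

Taking $D=cL$ shows that the curves of the different branches are $e^{-cL}$-close. The derivatives are then close by the bound on $E''$.

(c) Extend the interval so that it begins and ends with a full corridor. An orbit that enters one of its gates within $e^{-2D}$ of $a^m$ turns within $CD$ steps in the next corridor, and ends that corridor $e^{-cL}$-close to $a^{\iota(m)}$. It therefore follows descending branches from then on, losing at most $CD$ at each gate. The same holds backwards for the $r^m$. Since the index maps are shifts, we obtain $k$ descending and $k$ ascending orbits which alternate. Any other orbit follows a descending one as soon as it turns more than $CD$ steps before the end of a corridor. Likewise it has followed an ascending one if it turns more than $CD$ steps after the beginning of a corridor. This gives (F2).
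\end{proof}

\subsection{Critical points.}
Suppose that all crossing curves of a frame satisfy $|E'|\ge10/B$. If $(\theta,\tau)$ lies on a crossing curve of a gate starting at time $n$, we call $\theta+n\omega$ a \emph{critical point} at level $\tau$. Let two critical points $y,y'$ satisfy $\|y-y'-n\omega\|\le e^{-C\ell}$ with $|n|\le L/2$. Applying Lemma~\ref{l.gate}(a),(b) to the crossing orbit of $y$, in a box around $y'$, shows that $|n|\le C\ell$ and that the distance is at most $e^{-cL}$. We identify such points.

Finitely many critical points remain. Continuing them along their crossing curves, we obtain functions $c_1,\dots,c_\kappa:J\to\T$ with \emph{velocities} $c_i'=1/E'$, and $|c_i''|\le e^{C\ell}$. If $\kappa\le B$, we call the frame a \emph{state}. A \emph{visit at precision $\delta$} is a time $n$ at which $\theta+n\omega$ is within $\delta$ of some $c_i(\tau)$. A $D$-critical gate forces a visit at precision $e^{-D+C\ell}$ within $C\ell$ steps of the gate.

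Fix $\tau$ and an interval $P=[\theta^-,\theta^+]$ of length at most $h$. Let $W$ run from the middle of one corridor to the middle of another. Let $\iota_W(\theta)$ be the index of the basin which $a^0$ has reached at the end of $W$.

\begin{lem}\label{l.sweep}
Let $\ell\ll D\ll L$. In a state,
\begin{equation}\label{e.sweep}
\iota_W(\theta^-)-\iota_W(\theta^+)=\sum_i\sgn(c_i')\,\#\{n\in W:c_i(\tau)\in P+n\omega\},
\end{equation}
up to an error bounded by $C$ times the number of visits of $\theta^\pm$ at precision $e^{-D}$ during $W$. Moreover $\kappa>0$, and both signs occur among the velocities.
\end{lem}
\begin{proof}
For a single gate, \eqref{e.sweep} counts the curves crossed. If no gate is $2D$-critical at $\theta^\pm$, the shifts add up by the proof of Lemma~\ref{l.gate}(c). Otherwise, push the orbit up or down by $e^{-D}$ at the exit of each critical gate. This gives upper and lower bounds for which the shifts add up again, and it changes each affected shift by at most one.

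Now let $|W|\to\infty$. The left side of \eqref{e.sweep} is $o(|W|)$, since the rotation number does not depend on $\theta$. By equidistribution, $|P|\sum_i\sgn(c_i')=O(e^{-D})$. Taking $|P|=h$ shows that the sum is zero. If $\kappa=0$, then Lemma~\ref{l.gate}(c) provides an orbit which descends forever. It stays close to the orbits with the same initial value at nearby parameters, so that $J$ contains a plateau. This was excluded.
\end{proof}

\begin{lem}\label{l.hyp}
Outside a set of measure $e^{-L^{3/2}}$, the parameters of a state are hyperbolic, with all exponents at least $\lambda-C\sqrt{\ell/L}$ in modulus.
\end{lem}
\begin{proof}
Let $D=\sqrt{\ell L}$ and $N=D^4$. Outside a set of phases of measure $e^{-D/2}$, the interval $[0,N]$ is free by Lemma~\ref{l.gate}(c), so that $V[0,N]\ge(\lambda-CD/L)N-CD$ for all profiles. Apply Lemma~\ref{l.wegner} to the $(N,D^3)$-tame parameters.
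\end{proof}

\subsection{The parameter exclusion.}
Resonances between critical points of the same sign do no harm, even if they repeat many times. This is what allows us to treat Liouville frequencies.

\begin{lem}\label{l.refine}
Consider a state and $\tau_1\in J$. Let $\ell\ll D\ll L\le\ell'\ll L'$ and $e^{-D/2}\le h'\ll h$. Say that $i$ and $j$ are \emph{linked with order $n$} if $\|c_j(\tau_1)-c_i(\tau_1)-n\omega\|\le10Bh'$. Suppose that no link has $\ell'<|n|\le L'$, and that the links with $|n|\le\ell'$ divide the indices into \emph{groups} whose velocities have one sign.

Then $J'=[\tau_1-h',\tau_1+h']$ is a state with parameters $(C\ell',L'/2,\lambda-CD/L)$ and with $\kappa$ critical points. They can be labelled so that the $i$-th one is within $e^{-D/2}$ of $c_j+n\omega$ for some $j$ in the group of $i$ and $|n|\le C\ell'$. Its velocity is within $e^{-cD}$ of the convex hull of the velocities of this group on $J'$.
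\end{lem}
\begin{proof}
Given $\theta$, mark the visits of $(\theta,\tau_1)$ at precision $3Bh'$. They form clusters of length at most $\ell'$, separated by more than $L'$, and each cluster belongs to one group. Extend the clusters to the middles of the neighbouring old corridors and use them as new gates. The intervals between them are free by Lemma~\ref{l.gate}(c), so we obtain a frame.

Cut a new crossing orbit at its turning times in the old corridors. Each piece contains one old gate, and its total weight is the weight at this gate up to a factor $e^{C\ell}$. If the piece has depth at least $D$ on both sides, Lemma~\ref{l.gate}(a) applies to it, and its gate belongs to the cluster. Otherwise a neighbouring gate is lower by $cL$, so that the piece has relative weight at most $e^{-cL}$. The slope of the orbit is the weighted mean of the slopes of the pieces. This proves the claims on positions and velocities.

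It remains to count. Fix an interval $P$ of length $h'$. In each new gate all crossings have the same sign, so their number over $P$ is the modulus of the left side of \eqref{e.sweep}. Sum over the new gates of one group up to time $N$, and let $N\to\infty$. By equidistribution, the new and the old number of critical points in the group differ by $O(e^{-D}/h')<1$.
\end{proof}

\begin{prop}\label{p.tower}
Consider a state with $\kappa$ critical points. For a set of $\tau\in J$ of measure at least $h/2$ there is a \emph{tower}, that is, a sequence of states $J_r$ with the following properties.
\begin{itemize}
\item[(i)] Each $J_r$ has $\kappa$ critical points and rate at least $\lambda-C\sqrt{\ell/L}$, and contains $\tau$ in its middle half. Further, $L_r/\ell_r\to\infty$.
\item[(ii)] The velocities on $J_r$ converge uniformly to a vector $\sigma(\tau)$, and $|\sigma_i(\tau)-c_i'(\tau)|\le e^{-\ell}$.
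\item[(iii)] To all large consecutive denominators $q<Q$ one can assign $r\to\infty$ such that, with $D_r=\sqrt{\ell_rL_r}$,
\[
h_rq\to\infty,\qquad L_r=o(q),\qquad q\le e^{D_r/10}.
\]
\end{itemize}
Almost every hyperbolic parameter with a tower has rank $k$.
\end{prop}
\begin{proof}
We describe one step. Let $D=\sqrt{\ell L}$ and $\beta=e^{-D/100}$. Cut the middle half of $J$ into pieces of length about $\beta$. On each piece the velocities vary by less than $\beta^{2/3}$. Call $i$ and $j$ \emph{close} if their velocities differ by at most $\beta^{1/2}$ somewhere on the piece. Let $Q'$ be the first denominator above $\beta^{-10}$, let $q'$ be its predecessor, and put $h'=\sqrt D/Q'+\beta^{50}$.

The set $Y$ of points within $20Bh'$ of some $n\omega$ with $|n|\le\beta^4Q'$ has measure at most $\beta^3$. This is clear if $\sqrt D/Q'\ge\beta^{50}$. Otherwise it holds because these $n\omega$ lie within $\beta^4/q'$ of the multiples of $1/q'$. Divide the piece into intervals of length $h'$. Discard those whose midpoint $\tau_1$ satisfies $c_j(\tau_1)-c_i(\tau_1)\in Y$ for a pair that is not close. The relative velocity of such a pair is at least $\beta^{1/2}$, so we discard a proportion of at most $C\beta$.

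Next, we find $\beta^5Q'\le\ell'<L'\le\beta^4Q'$ with $L'/\ell'\ge e^{c\sqrt D}$ and no link of order between $\ell'$ and $L'$. If $\sqrt D/Q'\ge\beta^{50}$, there are at most $C\sqrt D$ orders below $Q'/4$, and the pigeonhole principle applies. Otherwise, two such orders of the same pair differ by an integer $m$ with $|m|/(2Q')\le\|mq'\omega\|\le Cq'\beta^{50}$. So $|m|\le\beta^{30}Q'$, and the pigeonhole principle applies again.

Lemma~\ref{l.refine} now gives a state around each remaining $\tau_1$. Its velocities are constant up to $e^{-cD}$ and differ from the old ones by at most $e^{-cD}$. The numbers $D$ grow so fast that the losses in measure, rate and velocity are summable, which gives (i) and (ii).

For (iii), let $Q_r$ be the denominator used to construct $J_r$, and take the last $r$ with $Q_r\le q$. Then $h_rq\ge\sqrt{D_{r-1}}$ and $L_r=o(Q_r)$. Since $q<Q_{r+1}$, we also have $q\le e^{D_r/10}$.

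Finally, let $\tau$ be hyperbolic and have a tower. For most $\theta$, the interval $[-D_r^2,D_r^2]$ is free with error $CD_r$. For large $r$, the orbits $A^m$ descend on it and follow different branches. So the rank is at most $k$, and it is at least $k$ almost everywhere.
\end{proof}

\subsection{The initial scale.}
Let $\cE\subset J_0$ be a set of hyperbolic parameters of rank $k$, of positive measure, and let $\eps,K>0$. By the theorems of Lusin and Egorov, there are a compact set $X\subset\T\times\cE$ of nearly full measure and numbers $\eta<\eps$ and $T$ with the following properties. On $X$, the points $A^m_0,R^m_0$ and their exponents are continuous, and these points are $10\eta$-separated. Any point at distance at least $\eta$ from the $R^m_0$ stays $\eta$-close to some $A^m$ from time $T$ on, and the symmetric statement holds in backward time.

Call $z$ \emph{typical} if $(\theta+n\omega,\tau)\in X$ for all but $\eps Q$ of the times $|n|\le KQ$, and if on this range the profiles of the $A^m$ and $R^m$ differ by at most $\eps Q$ from the linear functions given by their exponents.

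By Birkhoff's theorem, for most $\tau\in\cE$ and large $Q$, all phases outside a set of measure $\eps/4$ are typical, even with $\eps/2$ and $K+1$ in place of $\eps$ and $K$. An interval of length $\eps/Q$ has $Q$ disjoint iterates, so typical phases are $\eps/Q$-dense. Now let $\eps\to0$ and $K\to\infty$ slowly with $Q$, and apply Lebesgue's density theorem and Egorov's theorem. We obtain a compact set $\cE_1\subset\cE$ of positive measure such that, uniformly for $\tau_1\in\cE_1$ and for each fixed $K$,
\begin{equation}\label{e.typ}
\text{typical points are $o(1/Q)$-dense in the strip }\ |\tau-\tau_1|\le K/Q,
\end{equation}
and their exponents tend to those of $\tau_1$. For two typical points $z^\pm$ of the strip at distance $O(1/Q)$, call a time \emph{good} if both iterates lie in $X$. At good times, the corresponding sets $A_\pm$ and $R_\pm$ are $\eta$-close.

\begin{lem}\label{l.exp}
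Let $\tau_1\in\cE_1$, and let a time interval of length comparable to $Q$ be $(\lambda,o(Q))$-free on a square of size $c/Q$ in the strip \eqref{e.typ}. Then, in the middle half of the square, the profiles of its branches are linear up to $o(Q)$, and their slopes are the exponents of $\tau_1$ in their cyclic order.
\end{lem}
\begin{proof}
Choose typical points $z^-\preceq z\preceq z^+$ in the square. The orbits $A^m_\pm$ descend and are separated at good times. So, outside $o(Q)$ times, they are exponentially close to the branches $a^m(z^\pm)$. The same holds for the $R^m_\pm$. By Lemma~\ref{l.free}(b),
\[
a^m(z^-)\le a^m(z)\le a^m(z^+)<r^m(z^+)\le r^m(z)\le r^m(z^-).
\]
At good times this forces $a^m(z^+)-a^m(z^-)\le2\eta$ and $r^m(z^-)-r^m(z^+)\le2\eta$. So the profiles at $z$ and $z^-$ differ by $o(Q)$.
\end{proof}

\begin{lem}\label{l.initial}
For some $B$ and $\lambda$ there are states with $\ell\to\infty$ and $L/\ell\to\infty$.
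\end{lem}
\begin{proof}
Take a density point $\tau_1$ of $\cE_1$ at which $\rho$ is differentiable, and a large fixed $K$. Choose $\tau^\pm=\tau_1\pm(K+o(1))/Q$ in $\cE_1$. The mean over $\theta$ of $F^{[-Q,3Q]}_{(\theta,\tau^+)}(0)-F^{[-Q,3Q]}_{(\theta,\tau^-)}(0)$ is bounded. So we can choose $\theta$ such that this difference is bounded and both points $z^\pm=(\theta,\tau^\pm)$ are typical.

At a good time $n$, the orbit $A^m_+$ is close to $A_-^{m+s(n)}$ for some integer $s(n)$. It then lies above $R_-^{m+s(n)-1}$ and remains so. Hence $s$ is non-decreasing, and it has boundedly many jumps in $[-Q,3Q]$.

We claim that an interval on which $s$ is constant, say zero, is $(\lambda,o(Q))$-free for all $z^-\preceq z\preceq z^+$. Here $\lambda$ is the least modulus of an exponent of $\tau_1$. Let $a^m$ be the $z$-orbit which starts on $A^m_-$ at the first good time. It lies between the $z^\pm$-orbits of the same point, so it is $3\eta$-close to $A^m_-$ at all good times after $T$ steps. Define $r^m$ in the same way from the last good time. This gives (F1). For an orbit between $a^m$ and an adjacent $r$, let $t$ be the first good time at which it is $5\eta$-far from $r$, ignoring $T$ steps at both ends. The same comparison keeps it $6\eta$-close to $a^m$ at all good times after $t+T$. This gives (F2).

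Let $I$ be the interval of length $\|q\omega\|$ centred at $\theta$. Its return times are $Q$ and $Q+q$. If $K$ is large, the claim applies on $3I\times[\tau_1-1/Q,\tau_1+1/Q]$. Pass to a subsequence along which the jump times and the return times, divided by $Q$, converge. For an arbitrary phase, place gates of length $o(Q)$ at the returns to $I$ and at the jump times following each return. This gives a frame with $\ell=o(Q)$ and $L\ge cQ$.

By Lemma~\ref{l.gate}(a), each of its crossing curves is exponentially $\mathcal C^1$-close to a translate of one of the crossing curves over $3I$ that belong to the jumps of $s$. By monotonicity in $z$, the number of these is bounded in terms of the total increase of $s$. So their total length is $O(1/Q)$, with a constant independent of $B$. Cut them into arcs of length $e^{-C\ell}$, on which the slopes are almost constant. For large $B$, the levels that are crossed more than $B$ times, or that lie within $e^{-2C\ell}$ of a point of slope less than $20/B$ in modulus, have measure less than $1/Q$. A small interval around any other level is a state.
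\end{proof}

\section{Resonances and the proof of Theorem \ref{t.hyp}}\label{s.res}

\subsection{Generic velocities.}
Let $\cV_\kappa$ be the set of $(\sigma,\lambda)\in(\R\setminus\{0\})^\kappa\times(0,\infty)$ with the following property. For each $\eps>0$, there is a set of positive measure of hyperbolic parameters of rank $k$ whose exponents exceed $\lambda-\eps$ in modulus, and which have a tower with rates above $\lambda/2-\eps$ and $|\sigma(\tau)-\sigma|<\eps$.

This set is relatively closed. By Lemma~\ref{l.hyp} and Proposition~\ref{p.tower}, any state with $\kappa$ critical points yields a point of $\cV_\kappa$, namely an essential value of $\sigma(\tau)$. By Lemma~\ref{l.initial}, we can let $\kappa$ \emph{be minimal with $\cV_\kappa\neq\emptyset$}. We will construct a state with fewer critical points. This contradiction proves Theorem~\ref{t.hyp}.

The lattices $\{(n/Q,\,Q(n\omega+m)):n,m\in\Z\}$ have covolume one and bounded bases. Fix a sequence of denominators along which they converge to a lattice $\Lambda$. If the partial quotients of $\omega$ are unbounded, we also require $Q/q\to\infty$. If they are bounded, then $\Lambda$ has no non-zero vector on either axis. Let $\Gamma$ be the countable set of quotients of second coordinates of vectors in $\Lambda$.

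By Baire's theorem we can fix $(\sigma,\lambda)\in\cV_\kappa$ with the following property.
\begin{itemize}
\item[$(*)$] Any relation $\sigma_j-\sigma_i=\gamma(\sigma_{j'}-\sigma_{i'})$ with $\gamma\in\Gamma$ that holds at $\sigma$ holds on a neighbourhood of $(\sigma,\lambda)$ in $\cV_\kappa$.
\end{itemize}
By Lemma~\ref{l.sweep} both signs occur in $\sigma$. Let $i_+$ and $i_-$ be indices of the slowest positive and the slowest negative velocity. They have the largest and the smallest slope $1/\sigma_i$.

We fix $B$ large in terms of $\sigma$ and $k$, and then a large constant $M$. All asymptotic notation refers to $Q\to\infty$, and we pass to subsequences freely.

\subsection{Choice of a resonance.}
Given states and parameters $\tau$ depending on $Q$, we say that $(i,j)$ \emph{resonates with order $\nu$} if $\|c_j(\tau)-c_i(\tau)-n\omega\|=o(1/Q)$ for integers $n$ with $n/Q\to\nu$.

\begin{lem}\label{l.arith}
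There are states with $h\ge c/Q$, $\ell=o(Q)$, $L\ge cQ$, rate $\lambda-o(1)$ and velocities $\sigma+o(1)$, to which Lemma~\ref{l.exp} applies, and whose midpoints $\tau_*$ have the following properties.
\begin{itemize}
\item[(i)] For some $\bar\nu>0$, there is a resonance with order in $(0,\bar\nu]$, and there is none with order in $(\bar\nu,M\bar\nu]$. Resonances with order in $(0,\bar\nu]$ have $\sigma_i\ne\sigma_j$.
\item[(ii)] Resonances of the same order have the same difference $\sigma_j-\sigma_i$.
\item[(iii)] Each resonant pair satisfies $(\sigma_j-\sigma_i)/(\sigma_{i_+}-\sigma_{i_-})\in\Gamma$.
\end{itemize}
\end{lem}
\begin{proof}
For each $\eps$, take a set $\cE$ from the definition of $\cV_\kappa$, a density point $\tau_0$ of $\cE_1$, and a tower at $\tau_0$. Let $\eps\to0$. Each time, choose $Q$ in our sequence so large that the error terms in Proposition~\ref{p.tower}(ii),(iii) and in \eqref{e.typ} tend to zero, and that $\cE_1$ is $o(1/q)$-dense at distances $O(1/q)$ from $\tau_0$. We start from the state $J_r$ assigned to $Q$, and write $D=D_r$.

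We will work in a window $|\tau-\tau_1|\le K/Q$, where $\tau_1=\tau_0+(u+o(1))/q\in\cE_1$ and $u,K$ are constants. By a \emph{combination} we mean a function $y=c_j-c_i-c_{j'}+c_{i'}$ with non-zero limit velocity.

\emph{Unbounded partial quotients.} If $\|y-n\omega\|=o(1/q)$ and $n/Q\to\nu$, then $qy\to\pm\nu$ modulo $1$, with the sign of $q\omega$ minus the nearest integer. The limits of $q(c_j-c_i)$ are constant on the window and affine in $u$, with slope $\sigma_j-\sigma_i$. So the non-zero orders of pairs with $\sigma_i=\sigma_j$, including $i=j$, are bounded below in modulus by some $\nu_0>0$ independent of $u$. Put $\eta=\nu_0M^{-\kappa^2-2}$. Choose $u$ such that $0<\lim\|q(c_{i_+}-c_{i_-})\|<\eta$ and $\lim\|qy\|\ne0$ for all combinations. Replacing $n$ by $n+q$ moves $n\omega$ by about $1/Q$. So for large $K$, the pair $(i_+,i_-)$ resonates at more than $\kappa^2$ places of the window with order in $(-\eta,\eta)\setminus\{0\}$.

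\emph{Bounded partial quotients.} The points $(0,Q(c_j-c_i))$ converge in $\R^2/\Lambda$, and the limits move vertically with speeds proportional to $\sigma_j-\sigma_i$. Pairs with $\sigma_i=\sigma_j$ do not move, which gives $\nu_0$ and $\eta$ as before. The vertical flow is minimal. So for large $K$, in any window, $(i_+,i_-)$ resonates at more than $\kappa^2$ places with order in $(-\eta,\eta)$. A vertical line contains at most one point of $\Lambda$. So for large $u$, no combination comes within $CK/Q$ of any $n\omega$ with $n=o(Q)$ in the window. In particular the orders just found are non-zero.

In both cases, apply Lemma~\ref{l.refine} with $h'=K/Q+e^{-D/2}$. The orders of the links are either $o(Q)$ or at least $cQ$, and the first kind only joins equal limit velocities. We obtain states with $\ell=o(Q)$ and $L\ge cQ$. Up to translations by $o(Q)\omega$, the new critical points are within $e^{-D/2}=o(1/q)$ of old ones in the same group. So the preceding properties persist. Lemma~\ref{l.exp} improves the rate to $\lambda-o(1)$.

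Property (ii) holds throughout the window, by the choice of $u$. If a pair resonates at two of the places where $(i_+,i_-)$ does, then its ratio in (iii) is a quotient of second coordinates of two vectors of $\Lambda$. So at one of these places (iii) holds for all pairs, and we take it as $\tau_*$. Each ordered pair has at most one order in $(0,\nu_0)$, and (i) follows by the pigeonhole principle, with $\eta\le\bar\nu<\nu_0/M$.
\end{proof}

\subsection{Chains.}
From now on, $X\lesssim Y$ means $X\le e^{o(Q)}Y$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. Constants may depend on the resonance just chosen.

Take a resonance of least positive order, with integer $n$, and move $\tau_*$ by $o(1/Q)$ so that it becomes exact. Join two critical points if at $\tau_*$ they differ by $n'\omega$, with $0<|n'|\le M\bar\nu Q$, up to an exponentially small error. All other such distances may be assumed to be $\gtrsim1$. This divides the critical points into \emph{chains}. We only consider $\tau$ exponentially close to $\tau_*$. Then an orbit that passes exponentially close to one member of a chain does so for all of them. We call the corresponding gates \emph{sites}, and the intervals between consecutive sites \emph{bonds}.

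By Lemma~\ref{l.arith}(i), a chain takes time at most $(\bar\nu+o(1))Q$, and its sites have different limit velocities. By Lemma~\ref{l.gate}(c), its bonds and the $M\bar\nu Q/2$ steps before and after it are free with error $o(Q)$. So chains can serve as gates. This gives the \emph{chain frame}, with parameters $\ell''=C_0\bar\nu Q$, $L''=M\bar\nu Q/3$ and rate $\lambda-o(1)$. Here $C_0$ is a large constant depending only on $F$, and $\ell''\ll L''$ by the choice of $M$.

Lemma~\ref{l.exp} applies to the stretches between consecutive resonances. An \emph{edge} $e$ is a pair of adjacent branches $r,a$. It is \emph{upward} if $r<a$, and \emph{downward} otherwise. If its limit exponents are $\lambda_r$ and $-\lambda_a$, we put
\[
\frac1{\chi_e}=\frac1{\lambda_r}+\frac1{\lambda_a},\qquad\chi=\min_e\chi_e,\qquad G=\chi n,\qquad g=e^{-G}.
\]
Note that $\chi$ is smaller than the modulus of every exponent, that $e^{o(Q)}=g^{o(1)}$, and that $\ell''\ge3G$.

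Let $D^+$ and $D^-$ be the rise and the fall of a profile in a bond. We omit errors $o(Q)$. In a \emph{short} bond, of length $n+o(Q)$, we have $D^+/\lambda_r+D^-/\lambda_a=n$. Hence, for $t\ge0$,
\begin{equation}\label{e.short}
D^\pm\le(1-t)G\ \Rightarrow\ D^\mp\ge(1+ct)G,\qquad D^\pm\le(1+t)G\ \Rightarrow\ D^\mp\ge(1-Ct)G .
\end{equation}
Any other bond is called \emph{long}. For some $\eps_0>0$ it satisfies
\begin{equation}\label{e.long}
\max\{D^+,D^-\}\ge(1+\eps_0)G .
\end{equation}
Indeed, either Lemma~\ref{l.exp} applies to the whole bond, which has length at least $(1+c)n$, or it applies to two stretches of length at least $n$, on one of which the profile does not turn. We will decrease $\eps_0$ finitely many times.

In each bond, we now choose the $a^m$ with initial values independent of $z$, and the $r^m$ with final values independent of $z$. The resulting crossing curves of a single site are called its \emph{lines}. Their second derivatives are $\lesssim1$, and by Lemma~\ref{l.gate}(a) their slopes equal those of the state up to $e^{-cQ}$. Let $v_i$ be the slope of a line of site $i$ at level $\tau_*$.

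Let $u^-=a-x$ be the deviation of an orbit at the entrance of a site, and $u^+=x-r$ its deviation at the exit. The signed vertical distance $d$ from $z$ to the corresponding line satisfies
\begin{equation}\label{e.site}
d=\alpha^-u^-+\alpha^+u^+,\qquad \alpha^\pm>0,\quad\alpha^\pm\approx1 .
\end{equation}
By Lemma~\ref{l.free}(a), at the two ends of a bond
\begin{equation}\label{e.dev}
|u^\pm|\approx e^{-D^\pm},\quad\text{unless both sides are }\lesssim g^{1+\eps_0}.
\end{equation}
In the same way, any \emph{piece} of a chain, made of consecutive sites, has crossing curves and an index map.

\begin{lem}\label{l.prop}
Cut a chain into pieces, and let $z$ have vertical distance at least $y_P\ge g^2$ from the curves of each piece $P$. Suppose that in each bond from a piece $P$ to the next piece $P'$, $|u^+|\gtrsim y_P$ implies $|u^-|=o(y_{P'})$. Then the chain is not critical for $z$ in the chain frame, its index map is the composition of those of the pieces, and all these maps are shifts.
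\end{lem}
\begin{proof}
Changing $\tau$ by $\pm y_P/2$ does not change the index map of $P$. It moves the incoming $a^m$ and the outgoing $r^{m'}$ by at least $cy_P$, in opposite directions. By monotonicity, an orbit that enters $P$ within $o(y_P)$ of $a^m$ therefore leaves it with the predicted index and with $|u^+|\ge cy_P$. Induction along the chain proves the first two claims. The last one follows from Lemma~\ref{l.gate}(b) for the chain frame.
\end{proof}

Move $\tau_*$ by an exponentially small amount so that two lines of our resonance of least order meet at this level. We claim that near $\tau_*$ the $k$ lines of each site agree up to $g^{1+\eps_0}$.

Take a small $\eps_1>0$ and a level at distance $\approx g^{1-\eps_1}$ from $\tau_*$, on which the lines of different sites of a chain are $\gtrsim g^{1-\eps_1}$ apart. This is possible since their slopes differ. Suppose the lines of one site spread over more than $g^{1+c\eps_1}$. Then there is a point between them at distance $\approx g^{1+c\eps_1}$ from the nearest one. At this point the index map of the site is not a shift, although Lemma~\ref{l.prop} applies by \eqref{e.short}, \eqref{e.long} and \eqref{e.dev}. So the lines agree to this precision on the chosen level. Their slopes agree up to $g^{2\eps_1}$, so the same holds on all levels within $g^{1-\eps_1}$ of $\tau_*$. This proves the claim after decreasing $\eps_0$, and we now speak of \emph{the} line of a site.

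We may assume that any two lines of a chain are either $\lesssim g$ or at least $g^{1-\eps_0}$ apart at level $\tau_*$. A short bond is \emph{strong} if the first case holds for its two sites, and \emph{detuned} otherwise. There is at least one strong bond. A \emph{run} is a maximal sequence of at least two sites joined by strong bonds. By Lemma~\ref{l.arith}(ii), \emph{the limit velocities along a run form a non-constant arithmetic progression}. Fix $\eps>0$ much smaller than $\eps_0$.

\subsection{The outer zone of the resonance.}
\begin{lem}\label{l.pairs}
Every run consists of two sites with velocities of opposite signs, and $\chi_e=\chi$ for all edges.
\end{lem}
\begin{proof}
Consider the levels with $g^{1-\eps}\le\pm(\tau-\tau_*)\le2g^{1-\eps}$, for one choice of the sign. There, lines joined by a strong bond are $\approx g^{1-\eps}$ apart, and no two lines of a chain are essentially closer. By Lemma~\ref{l.prop}, the crossings of a chain lie within $g^{1+c\eps}$ of its lines, and the shift changes by one at each line.

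Take a crossing orbit near line $i$, and use \eqref{e.short}--\eqref{e.dev} inductively from both ends of the chain. At any other site $j$, the deviation on the side facing $i$ is $\approx|d_j|\gtrsim g^{1-\eps}$ and has the sign of $d_j$. The profile drops by at least $\eps G$ from each site to the next one in the direction of $i$. For a neighbour $j$ of $i$, the weight $W_j$ of its valley relative to that of $i$ is $\approx e^{-|D^+-D^-|}$. Hence $W_j\ge g^{C\eps}$ if the bond is strong and the orbit uses an edge with $\chi_e=\chi$. In all other cases $W_j\le g^{c\eps_0}$. Cutting the orbit at its turning times and using Lemma~\ref{l.gate}(a), we find that its slope is
\begin{equation}\label{e.tail}
v_i+\sum_jW_j\,(v_j-v_i+o(1))+O(g^{c\eps_0}),
\end{equation}
where the sum is over the neighbours joined to $i$ by strong bonds.

In particular, these levels form a state with $\kappa$ critical points, one for each line. By Lemma~\ref{l.gate}(b), the slope \eqref{e.tail} is the same for all $k$ branches, up to $g^3$. As the branch varies, the orbit uses all upward edges or all downward edges of a given strong bond. Which kind it uses depends on the sign of $d_j$, and hence changes with the sign of $\tau-\tau_*$.

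Apply Proposition~\ref{p.tower} to this state, and Lemma~\ref{l.hyp} to the state of Lemma~\ref{l.arith}. We obtain a point $(\sigma'',\lambda-o(1))\in\cV_\kappa$ whose slopes $1/\sigma_i''$ obey the bounds given by \eqref{e.tail} for every branch. We can also restrict the state of Lemma~\ref{l.arith} to an exponentially small neighbourhood of $\tau_*$ and increase its $\ell$ to $cQ$. This gives a second point $(\sigma',\lambda-o(1))\in\cV_\kappa$, with $1/\sigma_i'=v_i+O(g^{c\eps_0})$. Both points tend to $(\sigma,\lambda)$. By $(*)$ and Lemma~\ref{l.arith}(iii), the difference $\delta=\sigma''-\sigma'$ satisfies
\begin{equation}\label{e.rigid}
\delta_j-\delta_i=\frac{\sigma_j-\sigma_i}{\sigma_{i_+}-\sigma_{i_-}}\,(\delta_{i_+}-\delta_{i_-})
\end{equation}
for any two sites of a run.

Write $\mathrm{err}=O(g^{c\eps_0})$. Since $i_+$ has the largest slope and $i_-$ the smallest, \eqref{e.tail} gives $\delta_{i_+}\ge-\mathrm{err}$ and $\delta_{i_-}\le\mathrm{err}$. Suppose a run contains two positive velocities. Let $j$ be its fastest and $i$ its slowest positive site. Then $i$ has the largest slope in the run, so $\delta_i\ge-\mathrm{err}$. Since the velocities are monotone along the run, $j$ is an end of it, and its only neighbour in the run has larger slope. For a suitable sign of $\tau-\tau_*$ and a suitable branch, \eqref{e.tail} gives $\delta_j\le-g^{C\eps}$. So the left side of \eqref{e.rigid} is at most $-g^{C\eps}/2$, while the right side is at least $-\mathrm{err}$. This is a contradiction. Two negative velocities are excluded in the same way, and the first claim follows.

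Now each site of a run has just one term in the sum \eqref{e.tail}, and this term is the same for all branches, up to $\mathrm{err}$. So if one upward edge has $\chi_e=\chi$, then all upward edges do, and likewise for downward edges. But $\sum1/\chi_e$ is the same over the upward and over the downward edges. Hence $\chi_e=\chi$ for all edges.
\end{proof}

\subsection{The inner zone of the resonance.}
We cut each chain into pieces that are either runs, now called \emph{pairs}, or single sites. Let $p\ge1$ be the total number of pairs. We consider the levels $|\tau-\tau_*|\le t_1=g^{1-\eps}$.

\medskip\noindent\emph{Step 1: the curves of a pair.}
Let $v_+>0>v_-$ be the slopes of its lines, and fix an incoming branch. By Lemma~\ref{l.prop}, the pair has two crossing curves. They lie within $g^{1-o(1)}$ of the upper and the lower envelope of the two lines, and within $g^{1+c\eps}$ of them where the lines are $\gtrsim t_1$ apart. Cutting a crossing orbit at its turning time shows that the slopes of the curves lie in $[v_-,v_+]$, up to $g^{c\eps_0}$. We claim that
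\begin{equation}\label{e.curv}
|E''|\lesssim1/g .
\end{equation}
Let $t$ be the turning time in the bond. Applying \eqref{e.var} from the left and from the right, we find that $|dx_t|\lesssim\min\{e^{D^+},e^{D^-}\}\,|dz|$ along the curve. Since $\chi_e=\chi$, this is $\lesssim|dz|/g$. The rest of the orbit moves by $\lesssim|dx_t|+|dz|$. The normalised weights and the slope therefore obey the same bound, which proves \eqref{e.curv}.

\medskip\noindent\emph{Step 2: fewer crossings on average.}
Let $\alpha$ be the affine function with $\alpha(v_\pm)=|v_\pm|$. Then $\alpha(v)\ge|v|$ on $[v_-,v_+]$. With $c_1=\frac13\min_i|\sigma_i|^{-1}$, we have $\alpha(v)-|v|\ge c_1$ for $|v|\le c_1$.

Restrict each of the two curves to the interval of phases on which its envelope lies in the zone. As $\alpha$ is affine, $\int\alpha(E')\,d\theta$ depends only on the endpoints of the curve. So it equals the total variation of the envelope, up to $O(g^{1+c\eps})$. The variations of the two envelopes add up to $4t_1$, up to the same error.

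Let $\mathcal L$ be the total length of the set $\{|E'|\le c_1\}$, summed over the $2kp$ curves of all pairs and all branches. Each slope changes sign, so $\mathcal L\gtrsim g$ by \eqref{e.curv}. Let $\mathcal N(\tau)$ be the number of points of these curves on the level $\tau$. Removing $O(g^{1+c\eps})$ at both ends of the zone, we obtain
\[
\int\mathcal N\,d\tau\le\sum\int|E'|\,d\theta\le2kp\cdot2t_1-c_1\mathcal L+O(g^{1+c\eps}).
\]
Hence $\mathcal N<2kp$ on a set of levels of measure at least $c_2\mathcal L$, where $c_2=c_1/(4k\kappa)$.

Put $y=g^{1+5\eps}$, and cut the curves into $\lesssim g^{-2\eps}$ arcs of length $g^{1+\eps}$. By \eqref{e.curv} the slope is constant on each arc, up to $o(1)$. The levels within $Cy$ of an arc on which $|E'|\le c_2/4$ somewhere have measure at most $c_2\mathcal L/2$. The remaining arcs and the lines are monotone. Two of them with opposite signs, in the same chain, come within $Cy$ of each other on a set of levels of measure $O(y)$. The total measure of these sets is $\lesssim g^{1+\eps}=o(\mathcal L)$.

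So there is a level $\tau_1$ with the following three properties. First, $\mathcal N(\tau_1)<2kp$. Second, all curves of pairs have $|E'|\ge c_2/4$ within $Cy$ of this level. Third, any two lines or curves of a chain that come within $Cy$ of each other near this level have slopes of the same sign.

\medskip\noindent\emph{Step 3: the shift of a chain.}
On the level $\tau_1$, group the crossings of the pieces of a chain, for all branches, into clusters by joining points at distance at most $y$. Each cluster has diameter at most $Cy$ and a single sign.

At distance at least $y/3$ from the clusters, Lemma~\ref{l.prop} applies. For long bonds this follows from \eqref{e.long}. For a detuned bond, one of the two adjacent pieces has all its curves at distance $\gtrsim g^{1-\eps_0}$ from $z$, and we use \eqref{e.short}. So the crossings of the chain lie near the clusters. Across a cluster, the shift of the chain changes by $1/k$ times the number of points in the cluster. The sum of the moduli of these changes, over all clusters and chains, is
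\begin{equation}\label{e.count}
\frac{\mathcal N(\tau_1)}k+\kappa-2p<\kappa .
\end{equation}

\medskip\noindent\emph{Step 4: transversality.}
It remains to show that every crossing of a chain near a cluster, at a level within $g^2$ of $\tau_1$, has the sign of this cluster and a slope of modulus at least $c_2/8$.

Let $m_0$ be the minimum of the profile of the crossing orbit over the sites. We claim that in each bond between pieces the profile reaches height $m_0+(1+\eps_2)G$, with $\eps_2=c\eps_0$. For long bonds this is \eqref{e.long}. A detuned bond has a site $j$ with $|d_j|\gtrsim g^{1-\eps_0}$. By \eqref{e.site} and \eqref{e.dev}, one of the two depths at $j$ is at most $(1-\eps_0)G$. By \eqref{e.short} or \eqref{e.long}, the site $j$ then lies at least $\eps_0G$ above a neighbour, and hence above $m_0$. If its depth in our bond is at least $(1-\eps_0/2)G$, the claim follows. Otherwise it follows from \eqref{e.short}, applied to the other end of the bond.

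Cut the orbit at its turning times in these bonds. Pieces whose sites all lie above $m_0+\eps_2G/4$ have negligible weight. For any other piece there are two cases.

Suppose it is a single site, or a pair whose sites differ in height by more than $\eps_2G/4$. Then its lowest site carries almost all of its weight and, by the claim and the relation $D^+/\lambda_r+D^-/\lambda_a=n$, has depth at least $(1+c\eps_2)G$ on both sides. So $z$ is within $g^{1+c\eps_2}$ of the line of this site, and the piece has the slope of this line up to $o(1)$.

Otherwise it is a pair whose entrance and exit deviations are both $\lesssim g^{1+\eps_2/2}$. Keep the position of the orbit at its turning time inside the pair fixed. The conditions that the entrance deviation and the exit deviation vanish then define two curves, with slopes $v_\pm+o(1)$, which pass within distance $\lesssim g^{1+\eps_2/2}$ of $z$. Their intersection carries a crossing orbit of the pair which is exponentially close to our piece. So the piece has the slope of a curve of the pair at a point within $o(y)$ of $z$, up to $o(1)$.

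In both cases, the choice of $\tau_1$ shows that the slope of the piece has the sign of the cluster and modulus at least $c_2/4-o(1)$. The slope of the whole orbit is the weighted mean of the slopes of the pieces, which proves the assertion.

\medskip
The constant $c_2$ depends only on $\sigma$ and $k$, so we may assume that $B$ was chosen with $10/B<c_2/16$. Thus the chain frame on $[\tau_1-g^2,\tau_1+g^2]$ is a state. Since all crossings near a cluster have the same sign, its number of critical points is given by \eqref{e.count}, and is less than $\kappa$. This contradicts the minimality of $\kappa$ and completes the proof of Theorem~\ref{t.hyp}.\qed

\end{document}
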